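# Continuous fields of Kirchberg algebras and 2-periodic complexes of sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the separable continuous fields of UCT Kirchberg algebras over the unit interval, and over every compact metrizable space of dimension one, with no restriction on the K-theory of the fibres. Isomorphism classes of stable fields correspond bijectively to quasi-isomorphism classes of countable 2-periodic complexes of sheaves of abelian groups. For a prime $p$, the same holds in dimension at most $2p-3$ once the primes below $p$ are inverted, and it fails in dimension $2p$. We also prove a universal coefficient theorem for $E_X$ in this range. The main step is a new algebraicity theorem for perfect $KU$-modules that includes the prime 2.

## 1. Introduction

Throughout, $X$ is a compact metrizable space of finite covering dimension $d$, and all $C(X)$-algebras are separable. We write $A(U)$ for the ideal of an open set $U$ and $A(Z)$ for the quotient of a closed set $Z$. A *Kirchberg field* is a continuous $C(X)$-algebra whose fibres are Kirchberg algebras satisfying the UCT. It is *stable* if its fibres are. Isomorphisms of fields are $C(X)$-linear.

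By Kirchberg's theorem [Ki, Ga], stable Kirchberg fields are isomorphic if and only if they are $KK_X$-equivalent. The problem that motivates Dadarlat and Vaidyanathan [DV] is to compute $KK_X$ and to replace it by an algebraic invariant.

### Previous results

* For $d=0$ the problem was solved by Dadarlat–Pasnicu [DP] and Dadarlat–Meyer [DM], using K-theory with coefficients.
* For $X=[0,1]$, Dadarlat–Elliott [DE] classified the fields whose fibres have one K-group zero and the other torsion-free. The range of their invariant was studied in [DEN]. The paper [DV] reproves this classification. It also computes $E_{[0,1]}(A,B)$ for elementary algebras, which have finitely many singular points, when $E^1(A(x),B(y))=0$ for all $x,y$.
* Bentmann–Dadarlat [BD] classified fields over $[0,1]$ with rational K-theory, and some other special classes, by filtrated K-theory. Bentmann [Be] treated finite-dimensional $X$, assuming rational K-theory and vanishing boundary maps.
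* Filtrated K-theory is not a complete invariant when there is torsion [DM]. Finding an effective replacement over $[0,1]$ is posed as an open problem in [BD]. It is observed there that the coefficients one expects to need form a wild family.
* Bunke [Bu2] recently identified an $\infty$-categorical version of $E$-theory over $X$ with the category of $E$-valued sheaves on $X$. This is a description in terms of coherent homotopy data. It does not give an algebraic invariant.

### New results

For a subring $\Lambda\subset\mathbb Q$, let $D_2(X,\Lambda)$ be the derived category of 2-periodic complexes $C^0\rightleftarrows C^1$ of sheaves of $\Lambda$-modules on $X$. Call $C$ *countable* if its hypercohomology $H^*(Z;C)$ is countable for every closed $Z\subset X$.

Fix a prime $p$ and put
$$\Lambda=\mathbb Z[1/(p-1)!].$$
Call a $C(X)$-algebra *$\Lambda$-local* if the K-groups of its fibres are $\Lambda$-modules. **For $d\le1$ we can take $p=2$ below. Then $\Lambda=\mathbb Z$, and there is no condition on K-theory.**

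**Theorem A (classification and range).** *Suppose $d\le 2p-3$. To each $\Lambda$-local Kirchberg field $A$ over $X$ one can attach a countable complex $\mathbf K(A)\in D_2(X,\Lambda)$ and isomorphisms*
$$H^i(Z;\mathbf K(A))\cong K_i(A(Z))\qquad (Z\subset X\text{ closed},\ i\in\mathbb Z/2),\tag{1.1}$$
*compatible with restriction, with the following properties.*

1. *The map $A\mapsto\mathbf K(A)$ is a bijection from isomorphism classes of stable $\Lambda$-local Kirchberg fields to isomorphism classes of countable objects of $D_2(X,\Lambda)$. For stable $A,B$ and any isomorphism $\mathbf K(A)\to\mathbf K(B)$, some isomorphism $A\to B$ induces the same maps on the groups (1.1).*
2. *The map $A\mapsto(\mathbf K(A),[1_A])$ is a bijection from isomorphism classes of unital $\Lambda$-local Kirchberg fields to isomorphism classes of pairs $(C,u)$, with $C$ countable and $u\in H^0(X;C)$.*

The construction of $\mathbf K$ uses auxiliary choices, which are made once for $X$ and $p$.

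The invariant is defined on a larger class of algebras. Let $\mathcal B(X)$ be the bootstrap category of [DM]. Its objects are the $C(X)$-algebras $A$ such that each $A(U)$ is $E$-equivalent to a commutative algebra, and its morphism groups are $E_X(A,B)$. It contains all Kirchberg fields, and for these $E_X=KK_X$.

Let $\operatorname{Ph}$ be the ideal of *phantom* morphisms in $D_2(X,\Lambda)$. These are the morphisms that vanish on cohomology with coefficients in all finitely generated diagrams; see §3.1.

**Theorem B (universal coefficient theorem).** *Suppose $d\le2p-3$. The invariant $\mathbf K$ and the isomorphisms (1.1) extend to all $\Lambda$-local objects of $\mathcal B(X)$. For such $A,B$ there is a natural exact sequence*
$$0\to\operatorname{Ph}(\mathbf KA,\mathbf KB)\to E_X(A,B)\to \operatorname{Hom}_{D_2}(\mathbf KA,\mathbf KB)/\operatorname{Ph}\to0,$$
*whose quotient map respects composition. If $d\le 2p-4$, then $\mathbf K$ lifts to an equivalence between the $\Lambda$-local part of $\mathcal B(X)$ and the countable part of $D_2(X,\Lambda)$.*

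When the fibres have $K_1=0$, the invariant takes a very concrete form. Call a sheaf $M$ of abelian groups *countable* if $\Gamma(Z,M)$ is countable for all closed $Z$.

**Theorem C.** *Suppose $d\le1$. Isomorphism classes of stable Kirchberg fields over $X$ whose fibres have $K_1=0$ correspond bijectively to isomorphism classes of pairs*
$$(M,\kappa),\qquad M\text{ a countable sheaf},\quad\kappa\in\operatorname{Ext}^3_X(M,M).$$
*Here $\Gamma(Z,M)=K_0(A(Z))$. The group $\operatorname{Ext}^3_X(M,M)$ vanishes if the stalks of $M$ are torsion-free. It can be nonzero for $X=[0,1]$.*

Thus the Dadarlat–Elliott theorem holds over every one-dimensional $X$, and $\kappa$ is exactly what must be added when there is torsion. In §7 we show that Theorem A fails for $d=2p$. We do not decide the cases $d=2p-2$ and $d=2p-1$.

### Method

We pass from fields to sheaves of $KU$-modules, and from these to complexes. The first step (§4) is a version of Bunke's theorem. We prove it directly, because [Bu2] does not prove that its groups agree with the classical groups $E_X$.

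The second step rests on the following result. Recall that the homotopy $n$-category of an $\infty$-category retains the $(n-1)$-types of its mapping spaces.

**Theorem D.** *The $\infty$-categories of perfect modules over $KU_\Lambda$ and over the dg ring $\Lambda[\beta^{\pm1}]$, with $|\beta|=2$ and zero differential, have equivalent homotopy $(2p-2)$-categories. In particular, $\operatorname{Perf}_{KU}$ and $\operatorname{Perf}_{\mathbb Z[\beta^{\pm1}]}$ have equivalent homotopy 2-categories.*

Algebraicity results of this kind go back to Bousfield and Franke. For integral $KU$, the general theorem of Patchkoria–Pstrągowski [PP] compares only the ordinary homotopy categories. Patchkoria [Pa] obtained a triangulated equivalence after localizing at an odd prime. Those results cover all modules. We restrict to perfect modules and gain the extra level of coherence that gluing over an interval requires.

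We use the language of [HTT]. Mapping spectra are written $\operatorname{map}$, and $[-,-]=\pi_0\operatorname{map}$. The homotopy category of $\mathcal C$ is $h\mathcal C$. Limits and colimits of module spectra are homotopy limits and colimits.

## 2. Algebraicity of perfect modules

Put $m=2p-3$. In this section $R$ is either $KU_\Lambda$ or $\Lambda[\beta^{\pm1}]$.

For $c\ge0$, call a functor of $\infty$-categories *$c$-connected* if it is essentially surjective and its maps on mapping spaces have nonempty, $c$-connected homotopy fibres. Such a functor induces an equivalence of homotopy $(c+1)$-categories. So the next result implies Theorem D.

**Theorem 2.1.** *There are an $\infty$-category $\mathcal P$, a self-equivalence $\sigma$ of $\mathcal P$ and, for both choices of $R$, an $m$-connected functor*
$$\Phi_R:\mathcal P\to\operatorname{Perf}_R\quad\text{with}\quad\Phi_R\sigma\simeq\Sigma\Phi_R.$$
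*Moreover, both rings $R$ are algebras over one $E_\infty$-ring $k$, and there is a functor $\nu$ from finitely generated free $k$-modules to $\mathcal P$ with $\Phi_R\nu\simeq R\otimes_k-$.*

### 2.1. The ground ring

By Serre's theorem, the localized sphere spectrum has $\pi_r\mathbb S_\Lambda=0$ for $0<r<m$. The unit therefore gives an $E_\infty$-map $\Lambda=\tau_{\le m-1}\mathbb S_\Lambda\to\tau_{\le m-1}ku_\Lambda$. Set
$$k=\Lambda\times_{\tau_{\le m-1}ku_\Lambda}ku_\Lambda,\qquad\text{so that}\qquad \pi_*k=\Lambda\oplus\beta^{p-1}\Lambda[\beta].$$
For $p=2$ this is $ku$. The ring $\pi_*k$ is even and torsion-free, and $\pi_rk=0$ for $0<r\le m$. The two projections make $KU_\Lambda$ and $\Lambda[\beta^{\pm1}]$ into $k$-algebras. Unmarked tensor products of spectra in this section are over $k$.

A *Moore module* is a finite direct sum of $k$-modules of the form $k$ or $k/q^l$, where $q\ge p$ is prime. Let $V,W$ be Moore modules, put $G=\pi_0V$ and $H=\pi_0W$, and let $S$ be $k$ or $R$. Then $\pi_*(S\otimes W)=\pi_*S\otimes_\Lambda H$ is even. Also $V$ is the cofibre of a map of free modules that lifts a free resolution of $G$. Hence, naturally in $S$,
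$$\begin{aligned}\pi_{2j}\operatorname{map}_k(V,S\otimes W)&=\operatorname{Hom}_\Lambda(G,\pi_{2j}S\otimes_\Lambda H),\\ \pi_{2j-1}\operatorname{map}_k(V,S\otimes W)&=\operatorname{Ext}^1_\Lambda(G,\pi_{2j}S\otimes_\Lambda H).\end{aligned}\tag{2.1}$$
We record two consequences.

* **(M1)** For $r<m$, the group $\pi_r\operatorname{map}_k(V,W)$ vanishes unless $r\in\{-1,0\}$.
* **(M2)** The map $\operatorname{map}_k(V,W)\to\operatorname{map}_k(V,R\otimes W)$ is bijective on $\pi_{-1}$ and $\pi_0$.

### 2.2. Lifting the category of finitely generated modules

By (2.1), $\pi_m\operatorname{map}_k(V,W)=\operatorname{Ext}^1_\Lambda(G,H)$, which need not vanish. The key lemma removes this group by giving Moore modules extra structure.

**Lemma 2.2.** *There are a stable $\infty$-category $\mathcal N$, an exact functor $J:\mathcal N\to\operatorname{Mod}_k$ and a class $\mathcal M$ of objects of $\mathcal N$ with the following properties.*

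1. *Up to equivalence, the modules $Jb$ with $b\in\mathcal M$ are exactly the Moore modules.*
2. *For $b,b'\in\mathcal M$, the map $J:[b,b']\to[Jb,Jb']$ is bijective.*
3. *For $b,b'\in\mathcal M$ and $0<r\le m$, we have $\pi_r\operatorname{map}(b,b')=0$.*

The idea is to record a finite $q$-group $G$ by its subgroups $G[q^n]$, the inclusions $x$ between them, and the maps $y$ given by multiplication by $q$. This is a graded module over $\mathbb Z[x,y]/(xy-q)$, the ring familiar from the gauges of Fontaine and Jannsen. That ring can be lifted to $k$.

*Proof.* Fix a prime $q\ge p$. The $E_\infty$-ring $k[t]=k\otimes_{\mathbb S}\Sigma^\infty_+\mathbb N$ is even, and $t-q$ is not a zero divisor in its homotopy ring. The quotient of an even $E_\infty$-ring by a non-zero-divisor admits the structure of an $E_1$-algebra over that ring ([An]; see also [HW]). Choose such a structure on $k[t]/(t-q)$.

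Grade $k[x,y]=k\otimes_{\mathbb S}\Sigma_+^\infty\mathbb N^2$ by giving $x$ weight $1$ and $y$ weight $-1$. The monoid map $t\mapsto xy$ defines a $\mathbb Z$-graded $E_1$-algebra over $k[x,y]$,
$$S_q=k[x,y]\otimes_{k[t]}k[t]/(t-q),\qquad\pi_*S_q=(\pi_*k)[x,y]/(xy-q).$$
Its part of weight $n$ is a free $k$-module of rank one, generated by $x^n$ for $n\ge0$ and by $y^{-n}$ for $n\le0$.

Let $\mathcal N_q$ be the $\infty$-category of graded left $S_q$-modules. Define an exact functor to $\operatorname{Mod}_k$ by
$$J_qM=\operatorname{colim}\bigl(M_0\xrightarrow{x}M_1\xrightarrow{x}\cdots\bigr).$$
Let $S_qe_l$ be the free module on a generator of weight $l$. For $l\ge1$ put
$$b_{q,l}=\operatorname{cofib}\bigl(S_qe_0\to S_qe_l\bigr),\qquad e_0\mapsto y^le_l.$$
In the bases above, this map is the identity of $k$ in weights $n\le0$, and it is multiplication by $q^{\min(n,l)}$ in weights $n\ge0$. Thus $(b_{q,l})_0=0$ and $(b_{q,l})_n\simeq k/q^{\min(n,l)}$ for $n\geq 1$. Multiplication by $x$ is an equivalence from weight $l$ onwards. So $J_qb_{q,l}\simeq k/q^l$, generated by $e_l$.

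Evaluation at $e_l$ gives
$$\operatorname{map}(b_{q,l},b_{q,l'})\simeq\operatorname{fib}\bigl((b_{q,l'})_l\to(b_{q,l'})_0\bigr)=(b_{q,l'})_l\simeq k/q^{\min(l,l')}.$$
This has no homotopy in degrees $0<r\le m$, which is (3) for these objects.

The map $\pi_0(b_{q,l'})_l\to\pi_0J_qb_{q,l'}=\Lambda/q^{l'}$ is bijective if $l\ge l'$. If $l<l'$, it sends the generator $y^{l'-l}e_{l'}$ to $q^{l'-l}e_{l'}$. In both cases it is an isomorphism onto the $q^l$-torsion subgroup, which is $\operatorname{Hom}(\Lambda/q^l,\Lambda/q^{l'})$. By (2.1), this is (2) for these objects.

It remains to combine the primes and add the free module. Let $\mathcal N$ be the stable $\infty$-category of triples
$$(M,N,f),\qquad M=(M_q)\in\prod_q\mathcal N_q,\quad N\in\operatorname{Mod}_k,\quad f:\bigoplus_qJ_qM_q\to N,$$
and put $J(M,N,f)=N$. The functor $M\mapsto(M,\bigoplus_q J_qM_q,\mathrm{id})$ is left adjoint to the projection to $M$. Use it to regard the $b_{q,l}$ as objects of $\mathcal N$. The object $b_\infty=(0,k,0)$ corepresents $J$.

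By these adjunctions, the mapping spectra computed above are unchanged, and
$$\operatorname{map}(b_\infty,b)=Jb,\qquad\operatorname{map}(b_{q,l},b_\infty)=0,\qquad\operatorname{map}(b_{q,l},b_{q',l'})=0\quad(q\ne q').$$
Each of these satisfies (2) and (3). Let $\mathcal M$ consist of the finite sums of the objects $b_\infty$ and $b_{q,l}$. ∎

### 2.3. Proof of Theorem 2.1

We now add the odd objects and the maps between even and odd objects.

**The category.** Let $\mathcal G$ be the symmetric monoidal $\infty$-category of $\mathbb Z/2$-graded $k$-modules $V=(V_0,V_1)$. Let $k(n)$ denote $k$ placed in weight $n\bmod 2$. Let
$$T=\bigoplus_{n\ge0}\Sigma^nk(n)$$
be the free $E_1$-algebra in $\mathcal G$ on $\Sigma k(1)$. Augment it by sending the generator to zero, and let $\varepsilon=k\otimes_T-:\operatorname{LMod}_T\to\mathcal G$. For perfect $V$,
$$\operatorname{map}_T(T\otimes V,T\otimes W)=\bigoplus_{i\in\mathbb Z/2}\ \bigoplus_{n\ge0}\Sigma^n\operatorname{map}_k(V_i,W_{i+n}),$$
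and $\varepsilon$ induces the projection onto the summands with $n=0$.

Form the pullback of stable $\infty$-categories along $\varepsilon$ and $J\times J$:
$$\mathcal Q=\operatorname{LMod}_T\times_{\mathcal G}(\mathcal N\times\mathcal N).$$
There is an exact functor $\iota:\mathcal N\times\mathcal N\to\mathcal Q$ given by $\iota(b)=(T\otimes Jb,b)$. Let $\mathcal P\subset\mathcal Q$ be the full subcategory on the objects $\iota(b_0,b_1)$ with $b_0,b_1\in\mathcal M$.

Mapping spectra in a pullback are pullbacks. Therefore
$$\operatorname{map}_{\mathcal Q}(\iota b,\iota b')=\bigoplus_{i\in\mathbb Z/2}\Bigl(\operatorname{map}_{\mathcal N}(b_i,b_i')\oplus\bigoplus_{n\ge1}\Sigma^n\operatorname{map}_k(Jb_i,Jb'_{i+n})\Bigr).\tag{2.2}$$
We label the summands by $(i,n)$, with $n=0$ for $\operatorname{map}_{\mathcal N}(b_i,b_i')$.

**The functors.** Since $T$ is free, a right $T$-action on a graded $R$-module $N$ amounts to two $R$-linear maps $\Sigma N_0\to N_1$ and $\Sigma N_1\to N_0$. Let $\widetilde R=(R,\Sigma R)$, with the maps $\mathrm{id}_{\Sigma R}$ and $\beta:\Sigma^2R\to R$. Both maps are equivalences. Define
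$$\Phi_R(M,b)=(\widetilde R\otimes_TM)_0,\qquad\text{so that}\qquad\Phi_R(\iota b)=(R\otimes Jb_0)\oplus(\Sigma R\otimes Jb_1).$$

Let $P$ be a perfect $R$-module. Choose Moore modules $V_i$ with $\pi_0V_i\cong\pi_iP$ for $i=0,1$. Their presentations give maps $\Sigma^iR\otimes V_i\to P$ realizing these isomorphisms, and the sum of the two maps is an equivalence. Hence $\Phi_R:\mathcal P\to\operatorname{Perf}_R$ is essentially surjective.

**Connectivity.** Fix $i,j\in\mathbb Z/2$, and put $V=Jb_i$ and $W=Jb_j'$. The summands $(i,n)$ of (2.2) with $i+n\equiv j$ are the ones that map to the matrix entry
$$\operatorname{map}_R(\widetilde R_i\otimes V,\widetilde R_j\otimes W).\tag{2.3}$$
Such a summand maps by tensoring with $\widetilde R_i$ and then applying the action map $\Sigma^n\widetilde R_i\to\widetilde R_j$, which is an equivalence. So, up to an equivalence of the target, its map to (2.3) is
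$$\Sigma^n\operatorname{map}_k(V,W)\to\Sigma^n\operatorname{map}_k(V,R\otimes W),$$
preceded by $J$ when $n=0$.

Let $r\ge0$. Exactly one $n\in\{r,r+1\}$ satisfies $i+n\equiv j$. By (M2), together with Lemma 2.2(2) if $n=0$, this summand maps isomorphically to (2.3) on $\pi_r$. If $r\le m$, every other summand with $i+n\equiv j$ has $\pi_r=0$. For $n\ge1$ this follows from (M1), since $r-n<m$. For $n=0$ it is Lemma 2.2(3).

Thus $\Phi_R$ is bijective on $\pi_r$ of mapping spectra for $0\le r\le m$, and surjective on $\pi_{m+1}$. So it is $m$-connected.

**Suspension and free modules.** Let $\sigma$ exchange the weights:
$$\sigma(M,(b_0,b_1))=(M\otimes k(1),(b_1,b_0)).$$
It preserves $\mathcal P$. The functors $\Phi_R\sigma$ and $\Sigma\Phi_R$ are given by the $(R,T)$-bimodules $k(1)\otimes\widetilde R$ and $\Sigma k\otimes\widetilde R$.

A bimodule $N$ whose two action maps are equivalences is determined up to equivalence by $N_0$ and the homotopy class of the composite $\Sigma^2N_0\to N_0$. For both of our bimodules, $N_0=\Sigma R$ and the composite is multiplication by $\beta$. No sign occurs, because the two composites differ by a cyclic permutation of three circle coordinates, which has degree one. Hence $\Phi_R\sigma\simeq\Sigma\Phi_R$.

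Finally, put $\nu(F)=\iota((0,F,0),0)$. ∎

### 2.4. Diagrams

**Lemma 2.3.** *Let $\Phi:\mathcal A\to\mathcal A'$ be $c$-connected, and let $P$ be a finite poset whose nerve has dimension at most $d\le c$. Then $\operatorname{Fun}(P,\mathcal A)\to\operatorname{Fun}(P,\mathcal A')$ is $(c-d)$-connected.*

*Proof.* Model $\Phi$ by the coherent nerve of a fibration between fibrant simplicial categories. We claim that it has the right lifting property for $\partial\Delta^j\subset\Delta^j$ when $0\le j\le c+2$.

For $j=0$ this follows from essential surjectivity. For $j\ge1$, the simplicial categories $\mathfrak C[\partial\Delta^j]\subset\mathfrak C[\Delta^j]$ differ in one mapping space only, and there the inclusion is that of the boundary of a $(j-1)$-cube. A Kan fibration with $c$-connected fibres has the lifting property for this inclusion when $j-1\le c+1$. This proves the claim.

The inclusion $NP\times\partial\Delta^j\subset NP\times\Delta^j$ adds only simplices of dimension at most $d+j$. So $\operatorname{Fun}(P,\Phi)$ has the lifting property for $\partial\Delta^j\subset\Delta^j$ when $j\le c-d+2$. It is therefore surjective on objects. The Kan fibrations that it induces on the mapping spaces $\operatorname{Hom}^{\mathrm R}$ of [HTT, §1.2.2] have the lifting property for $\partial\Delta^j\subset\Delta^j$ when $j\le c-d+1$. Their fibres are thus $(c-d)$-connected. ∎

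## 3. Sheaves

In §§3.1–3.2, $R$ is any ring spectrum with countable homotopy groups.

### 3.1. Finite models and coefficients

Approximation of $X$ by finite spaces is used in [DM, BD]. We need finite models of dimension at most $d$.

By the Menger–Nöbeling theorem [HuW, Ch. V], we may embed $X$ in $\mathbb R^{2d+1}$ so that each point has at most $d$ rational coordinates. Enumerate the hyperplanes $\{x_i=a\}$ with $a\in\mathbb Q$. Each point of $X$ has a sign vector in $\{-,0,+\}^n$ that records its position relative to the first $n$ hyperplanes.

Let $P_n$ be the set of sign vectors that occur, ordered coordinatewise by $0<+$ and $0<-$. Each vector has at most $d$ zeros, so **the nerve of $P_n$ has dimension at most $d$**. Forgetting the last sign gives a monotone map $P_{n+1}\to P_n$.

For $\xi\in P_n$, let $Z_\xi$ be the closed set of points whose sign vector is $\le\xi$. The unions of these sets form a lattice $L_n$, isomorphic to the lattice of down-sets of $P_n$. Put $L=\bigcup_nL_n$. The maximal diameter of the sets $Z_\xi$, $\xi\in P_n$, tends to zero. So every closed subset of $X$ has a neighbourhood basis in $L$.

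Let $\mathcal S_R$ be the $\infty$-category of functors $F:L^{op}\to\operatorname{Mod}_R$ satisfying
$$F(\emptyset)=0,\qquad F(Y\cup Z)\xrightarrow{\ \simeq\ }F(Y)\times_{F(Y\cap Z)}F(Z).\tag{3.1}$$
A functor on $L_n^{op}$ satisfying (3.1) is the same as a diagram $\xi\mapsto F(Z_\xi)$ on $P_n^{op}$. Indeed, (3.1) is equivalent to $F(Z)=\lim_{Z_\xi\subset Z}F(Z_\xi)$, by induction on the size of the down-set. Hence
$$\mathcal S_R=\lim_n\operatorname{Fun}(P_n^{op},\operatorname{Mod}_R).$$

The transition functors are right Kan extensions. Their left adjoints are given by precomposition with $P_{n+1}\to P_n$. They preserve compact objects, which are the diagrams of perfect modules. By [HTT, §5.5.7],
$$\mathcal S_R=\operatorname{Ind}(\mathcal C_R),\qquad\text{where}\quad\mathcal C_R=\operatorname*{colim}_n\operatorname{Fun}(P_n^{op},\operatorname{Perf}_R).$$

For $Z\in L_n$, let $R[Z]$ be the diagram that is constant with value $R$ on the down-set of $Z$ and is zero elsewhere. Then $\operatorname{map}(R[Z],F)=F(Z)$. These objects generate $\mathcal C_R$ as a thick subcategory. In particular $h\mathcal C_R$ is essentially countable.

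A *module* over $h\mathcal C_R$ is an additive functor $(h\mathcal C_R)^{op}\to\mathrm{Ab}$. Each $F\in\mathcal S_R$ defines a module
$$\underline F(W)=[W,F].$$
For a diagram $W$ on $P_n^{op}$, this is the group of homotopy classes of maps from $W$ to the diagram $\xi\mapsto F(Z_\xi)$. We regard it as cohomology with coefficients in $W$. The use of all such coefficients was suggested, for the two-point space, in [BD].

A morphism is *phantom* if it induces zero on these modules. We call $F$ *countable* if all $\pi_*F(Z)$ are countable. The next lemma is the classical argument of Brown and Adams [Ad].

**Lemma 3.1.** *The countable objects of $\mathcal S_R$ are exactly the colimits of sequences in $\mathcal C_R$. For countable $F$ and any $G$ there is a natural exact sequence*
$$0\to\operatorname{Ext}^1(\underline F,\underline G\circ\Sigma)\to[F,G]\to\operatorname{Hom}(\underline F,\underline G)\to0.\tag{3.2}$$
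*Consequently, $F\mapsto\underline F$ identifies the category of countable objects modulo phantoms with the category of sequential colimits of representable modules.*

*Proof.* A sequential colimit of objects of $\mathcal C_R$ is countable, because $R[Z]$ is compact.

Conversely, let $F$ be countable. The category of pairs $(W\in h\mathcal C_R,\ w\in[W,F])$ is essentially countable. It is filtered, because $\mathcal C_R$ has finite sums and cofibres. Choose a cofinal sequence $(W_j,w_j)$. The resulting map $\operatorname{colim}W_j\to F$ induces an isomorphism of modules, so it is an equivalence.

The telescope triangle $\bigoplus W_j\to\bigoplus W_j\to F$ gives a projective resolution
$$0\to\bigoplus\underline{W_j}\to\bigoplus\underline{W_j}\to\underline F\to0.$$
Applying $[-,G]$ to the triangle and using the Yoneda lemma gives (3.2). The last assertion follows, since every sequence in $h\mathcal C_R$ lifts to $\mathcal C_R$. ∎

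### 3.2. Recognizing sheaves

Let $\operatorname{Shv}(X;R)$ be the $\infty$-category of sheaves of $R$-modules. We use three standard facts.

* Since $d<\infty$, equivalences of sheaves are detected on stalks [HTT, §7.2].
* For the same reason, $h\operatorname{Shv}(X;\Lambda)$ is the usual derived category of sheaves of $\Lambda$-modules [SAG, §2.1.2]. A dg module over $\Lambda[\beta^{\pm1}]$ is a 2-periodic complex, so $h\operatorname{Shv}(X;\Lambda[\beta^{\pm1}])=D_2(X,\Lambda)$.
* Setting $F(Z)=\operatorname{colim}_{U\supset Z}F(U)$ identifies sheaves with functors on all closed sets that satisfy (3.1) and the condition $F(Z)=\operatorname{colim}_{Z\subset\operatorname{int}Y}F(Y)$ [HTT, Theorem 7.3.4.9]. In this description colimits are computed objectwise.

For closed $Z$, let $\mathfrak n(Z)=\{Y\in L:Z\subset\operatorname{int}Y\}$. Call $F\in\mathcal S_R$ *continuous* if
$$\operatorname*{colim}_{Y\in \mathfrak n(Z)}\pi_*F(Y)\xrightarrow{\ \cong\ }\pi_*F(Z)\qquad\text{for all }Z\in L.\tag{3.3}$$

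**Lemma 3.2.** *Restriction to $L$ identifies $\operatorname{Shv}(X;R)$ with the full subcategory of continuous objects of $\mathcal S_R$.*

*Proof.* For continuous $F$ and any closed $Z$, put $\overline F(Z)=\operatorname{colim}_{Y\in \mathfrak n(Z)}F(Y)$. This extends $F$ by (3.3), and it satisfies the neighbourhood condition by construction.

By compactness, unions and intersections of members of $\mathfrak n(Z_1)$ and $\mathfrak n(Z_2)$ are cofinal in $\mathfrak n(Z_1\cup Z_2)$ and $\mathfrak n(Z_1\cap Z_2)$, respectively. Filtered colimits commute with pullbacks, so $\overline F$ satisfies (3.1).

Conversely, every sheaf is recovered from its restriction by this formula, since $\mathfrak n(Z)$ is a neighbourhood basis of $Z$. ∎

The same formula shows that a sheaf with countable homotopy groups on $L$ has countable homotopy groups on all closed sets. So our two notions of countability agree. Write $\operatorname{Shv}^c$ for the countable sheaves.

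### 3.3. The comparison

**Theorem 3.3.** *If $d\le2p-3$, there is an equivalence*
$$\Theta:h\operatorname{Shv}^c(X;KU_\Lambda)/\operatorname{Ph}\ \xrightarrow{\ \simeq\ }\ h\operatorname{Shv}^c(X;\Lambda[\beta^{\pm1}])/\operatorname{Ph}.$$
*There are isomorphisms $\pi_*(\Theta F)(Z)\cong\pi_*F(Z)$ and $\operatorname{Ph}(F,G)\cong\operatorname{Ph}(\Theta F,\Theta G)$, natural in $F$, $G$ and the closed set $Z$. If $d\le2p-4$, then $\Theta$ lifts to an equivalence of the homotopy categories themselves.*

*Proof.* Put $\mathcal C_{\mathcal P}=\operatorname{colim}_n\operatorname{Fun}(P_n^{op},\mathcal P)$. Mapping spaces in a filtered colimit of $\infty$-categories are the filtered colimits of the mapping spaces. By Theorem 2.1 and Lemma 2.3, both functors
$$\mathcal C_{KU_\Lambda}\longleftarrow\mathcal C_{\mathcal P}\longrightarrow\mathcal C_{\Lambda[\beta^{\pm1}]}$$
are $(m-d)$-connected. Since $m-d\ge0$, they induce an equivalence
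$$\theta:h\mathcal C_{KU_\Lambda}\simeq h\mathcal C_{\Lambda[\beta^{\pm1}]}.$$

Like every equivalence of additive categories, $\theta$ is additive. It commutes with $\Sigma$, because both suspensions come from $\sigma$. It matches the two functors $Z\mapsto R[Z]$, because both come from $Z\mapsto\nu\circ k[Z]$.

By Lemma 3.1, $\theta$ induces an equivalence between the countable objects of the two categories $\mathcal S_R$, modulo phantoms. This equivalence preserves the groups $\pi_iF(Z)=\underline F(\Sigma^iR[Z])$ and their restriction maps. So it preserves condition (3.3), and Lemma 3.2 gives $\Theta$. The isomorphisms on homotopy groups extend to all closed $Z$ by taking colimits over $\mathfrak n(Z)$. The phantom groups agree by (3.2).

Now suppose $m-d\ge1$. Let $\mathcal I\subset\operatorname{Ind}(\mathcal C_{\mathcal P})$ be the full subcategory of colimits of sequences in $\mathcal C_{\mathcal P}$. For both $R$, the induced functor $\mathcal I\to\mathcal S_R$ has the countable objects as its essential image. On both sides, mapping spaces have the form
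$$\lim_i\operatorname*{colim}_j\operatorname{Map}(W_i,W_j').$$
The homotopy fibres of the map between them are thus limits of towers of simply connected spaces. Such limits are nonempty and connected.

So $h\mathcal I$ is equivalent to the homotopy category of countable objects of $\mathcal S_R$ for both $R$. The resulting equivalence acts on the modules $\underline F$ through $\theta$. It therefore restricts to sheaves and lifts $\Theta$. ∎

## 4. From $C(X)$-algebras to sheaves

We use the following known results.

* **(F1)** [DM, §2] The groups $E_X$ form a triangulated category $\mathfrak E(X)$ in which countable direct sums are coproducts. The functor from $C(X)$-algebras to $\mathfrak E(X)$ is the universal half-exact, stable, homotopy invariant functor. Evaluation at the unit gives $E_X^*(C(X),B)\cong K_*(B)$.
* **(F2)** [DM, Theorem 4.6] A morphism in $\mathcal B(X)$ is invertible if it induces isomorphisms $K_*(A(U))\to K_*(B(U))$ for all open $U$.
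* **(F3)** [PT, Theorem 4.7] If $A$ is nuclear and continuous, then $KK_X(A,B)=E_X(A,B)$.
* **(F4)** [BD, §2], [Da, Theorem 1.4 and §2] Continuous fields over $X$ with Kirchberg fibres are nuclear and $\mathcal O_\infty$-stable. They are stable if their fibres are stable. They lie in $\mathcal B(X)$ if their fibres satisfy the UCT.
* **(F5)** [Ki], [Ga, Theorems E and G] Between continuous fields with stable Kirchberg fibres, every $KK_X$-class comes from a $C(X)$-linear $*$-homomorphism, and every invertible class comes from an isomorphism. Between unital continuous fields with Kirchberg fibres, every invertible class that preserves $[1]$ comes from an isomorphism.
* **(F6)** [Da, Theorem 2.5] Every nuclear continuous $C(X)$-algebra is $KK_X$-equivalent to a unital continuous field with Kirchberg fibres.

Let $K$ be the K-theory functor from C\*-algebras to $\operatorname{Mod}_{KU}$ (see [Bu1]). It is stable and homotopy invariant. It preserves inductive limits and takes extensions to fibre sequences. For a $C(X)$-algebra $A$, put
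$$\mathscr KA(Z)=K(A(Z)).$$

The algebra $A(Y\cup Z)$ is the pullback of the surjections from $A(Y)$ and $A(Z)$ onto $A(Y\cap Z)$. Also, $A(Z)$ is the inductive limit of the $A(Y)$ over the closed neighbourhoods $Y$ of $Z$. So $\mathscr KA$ is a countable sheaf, with stalks $K(A(x))$.

The functor $A\mapsto A(Z)$ is exact. By (F1), we obtain a functor
$$\mathscr K:\mathfrak E(X)\to h\operatorname{Shv}^c(X;KU)$$
that preserves mapping cone triangles and countable sums. A comparison of stalks shows that $\mathscr KC(X)$ is the constant sheaf $KU$, and that $\mathscr KC_0(U)$ is the extension by zero of the constant sheaf on $U$.

**Proposition 4.1** (compare [Bu2]). *The functor $\mathscr K:\mathcal B(X)\to h\operatorname{Shv}^c(X;KU)$ is an equivalence. Every object of $\mathcal B(X)$ is isomorphic in $\mathcal B(X)$ to a unital Kirchberg field, and hence also to a stable one.*

*Proof.* Let $\mathcal L$ be the smallest triangulated subcategory of $\mathfrak E(X)$ that is closed under isomorphisms and countable sums and contains every $C_0(U)$. Then $\mathcal L\subset\mathcal B(X)$. Write
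$$\gamma(A,B):E_X^*(A,B)\to[\mathscr KA,\mathscr KB]_*$$
for the map induced by $\mathscr K$.

*Step 1: $\gamma(A,B)$ is bijective for $A\in\mathcal L$ and all $B$.*

For $A=C(X)$, both sides are $K_*(B)$ by evaluation at the unit.

If $A$ and $B$ are supported on disjoint closed sets, both sides vanish. For sheaves this is clear. For $E_X$, choose $f\in C(X)$ that acts as $1$ on $A$ and as $0$ on $B$. An asymptotically $C(X)$-linear morphism then satisfies $\varphi_t(a)=\varphi_t(fa)\sim f\varphi_t(a)=0$.

Given an open set $U$, choose open sets $U_j$ with union $U$ and closed sets $Z_j$ with
$$\overline{U_j}\subset\operatorname{int}Z_j\subset Z_j\subset U_{j+1}.$$
Apply the vanishing statement to the pairs $(C(X\setminus U_{j+1}),B(Z_j))$ and $(C_0(U_j),B(X\setminus Z_j))$. The long exact sequences give isomorphisms of arrows
$$\gamma(C(X),B(Z_j))\cong\gamma(C_0(U_{j+1}),B(Z_j)),\qquad\gamma(C_0(U_j),B)\cong\gamma(C_0(U_j),B(Z_j)).$$
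Hence the transition from $\gamma(C_0(U_{j+1}),B)$ to $\gamma(C_0(U_j),B)$ factors through the bijection $\gamma(C_0(U_{j+1}),B(Z_j))$. The maps $\gamma(C_0(U_j),B)$ therefore form a pro-isomorphism of towers. So they induce isomorphisms on $\lim$ and $\lim^1$.

By (F2) and the continuity of K-theory, $C_0(U)$ is the homotopy colimit of the $C_0(U_j)$ in $\mathfrak E(X)$. The Milnor sequences now show that $\gamma(C_0(U),B)$ is bijective. Step 1 follows by the five lemma and compatibility with sums.

*Step 2: every countable sheaf $F$ lies in the essential image of $\mathcal L$.*

By Step 1, this image is closed under cofibres and countable sums. Each class in $\pi_*F(Z)$, with $Z\in L$, extends to an open set $U\supset Z$. It is therefore in the image of a map from a shift of $\mathscr KC_0(U)$ to $F$.

There are countably many such classes. So there is a map $Q\to F$ from a countable sum of such shifts that is surjective on $\pi_*(-)(Z)$ for every $Z\in L$. Its cofibre $F_1$ is countable.

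Iterating gives $F\to F_1\to F_2\to\cdots$, where each map is zero on all these groups. Thus $\operatorname{colim}F_j=0$, and $F=\operatorname{colim}\operatorname{fib}(F\to F_j)$. Each of these fibres lies in the image of $\mathcal L$, and hence so does $F$.

*Step 3: $\mathcal L=\mathcal B(X)$.*

Let $A\in\mathcal B(X)$. Steps 1 and 2 give $A'\in\mathcal L$ and a morphism $A'\to A$ that $\mathscr K$ sends to an equivalence. By the six-term sequences, it induces isomorphisms on the K-theory of all the ideals. So it is invertible by (F2). This proves the first assertion.

*Step 4: realization.*

Consider the objects of $\mathfrak E(X)$ that are isomorphic to nuclear continuous $C(X)$-algebras. They include the $C_0(U)$, and they are closed under suspension and countable sums.

They are also closed under cones. By (F3), (F5) and (F6), any morphism between them is isomorphic to a $C(X)$-linear $*$-homomorphism $A\to B$ of nuclear continuous algebras. Its mapping cone is nuclear. It is continuous because it is a $C(X)$-subalgebra of $A\oplus C_0((0,1],B)$.

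So these objects include all of $\mathcal L=\mathcal B(X)$. By (F6), every object of $\mathcal B(X)$ is isomorphic to a unital continuous field with Kirchberg fibres. Each fibre $A/A(X\setminus\{x\})$ is nuclear and lies in the $E$-theoretic bootstrap class. It is thus $KK$-equivalent to a commutative algebra, and it satisfies the UCT. ∎

## 5. Proofs of Theorems A and B

The category $\operatorname{Shv}(X;KU_\Lambda)$ is the full subcategory of $\operatorname{Shv}(X;KU)$ on which $(p-1)!$ acts invertibly. This condition can be tested on stalks. So Proposition 4.1 identifies the $\Lambda$-local part of $\mathcal B(X)$ with $h\operatorname{Shv}^c(X;KU_\Lambda)$. Define
$$\mathbf K(A)=\Theta(\mathscr KA).$$
In other words, $\mathbf K(A)$ is the countable complex whose cohomology with coefficients is, through $\theta$, the K-theory of $A$ with coefficients.

**Proof of Theorem B.** Combine Proposition 4.1 with Theorem 3.3. This also gives (1.1). ∎

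**Proof of Theorem A.** Phantom morphisms vanish on all the groups $\pi_*F(Z)$. So a morphism of sheaves that is invertible modulo phantoms is an equivalence. It follows that $\mathbf K$ is a bijection from the $E_X$-equivalence classes of $\Lambda$-local objects of $\mathcal B(X)$ to the isomorphism classes of countable complexes. It also follows that each isomorphism $\mathbf KA\to\mathbf KB$ lifts, modulo phantoms, to an $E_X$-equivalence.

Every $E_X$-equivalence class contains a stable Kirchberg field, by Proposition 4.1. An $E_X$-equivalence between stable Kirchberg fields comes from an isomorphism, by (F3)–(F5). This proves (1). The unital case of (F5) proves injectivity in (2).

For surjectivity in (2), let $(C,u)$ be given. Choose a unital Kirchberg field $A$ with $\mathbf KA\cong C$. It is $\mathcal O_\infty$-stable, hence properly infinite. By [Cu], the element $u\in K_0(A)$ is the class of a full projection $e\in A$. The corner $eAe$ is a unital Kirchberg field. Its inclusion in $A$ induces isomorphisms on the K-theory of all fibres, and hence an equivalence of sheaves. So its invariant is $(C,u)$. ∎

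**Remark 5.1.** Put $\underline K(A)=\underline{\mathscr KA}$. Under the hypotheses of Theorem B, (3.2) becomes a universal multicoefficient theorem
$$0\to\operatorname{Ext}^1(\underline K(A),\underline K(SB))\to E_X(A,B)\to\operatorname{Hom}(\underline K(A),\underline K(B))\to0.$$
Through $\theta$, the category of operations is purely algebraic. It is the colimit of the 2-periodic derived categories of finitely generated representations of the posets $P_n^{op}$. Theorem A shows that one need not list these coefficients, since the single complex $\mathbf K(A)$ carries all the information.

**Remark 5.2.** By the proof of Lemma 3.1, $\operatorname{Ph}(\mathbf KA,\mathbf KB)$ is $\lim^1$ of a tower of countable groups. So it is zero or uncountable [Gr]. Hence, whenever $E_X(A,B)$ is countable, Theorem B gives
$$E_X(A,B)\cong\operatorname{Hom}_{D_2}(\mathbf KA,\mathbf KB).$$
By the exact sequences in [DV, §§3–4], this applies to all elementary $C[0,1]$-algebras whose fibres satisfy the UCT and have finitely generated K-theory. No vanishing assumption on $E^1$ is needed.

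## 6. Proof of Theorem C

Let $d\le1$. Then sheaf cohomology on closed subsets of $X$ vanishes above degree one.

**Lemma 6.1.** *Let $M,N$ be sheaves of abelian groups on $X$, with $M$ countable.*

1. *The group $H^1(Z;M)$ is countable for all closed $Z$.*
2. *If $M$ has torsion-free stalks, then $\operatorname{Ext}^j_X(M,N)=0$ for $j\ge3$.*
3. *The sheaf $N$ has injective dimension at most $3$.*

*Proof.* Use §3 with $R=\mathbb Z$, and regard $N$ as the object $Z\mapsto R\Gamma(Z,N)$ of $\mathcal S_{\mathbb Z}$. Let $N_n$ be the diagram $\xi\mapsto\Gamma(Z_\xi,N)$ on $P_n^{op}$, placed in degree zero. We claim that
$$\operatorname{map}(W,N)\simeq\operatorname*{colim}_n\operatorname{map}_{P_n}(W,N_n)\qquad(W\in\mathcal C_{\mathbb Z}).\tag{6.1}$$

It suffices to check this for $W=\mathbb Z[Z]$. At stage $n$, the cofibre of the comparison map is a shift of the cochain complex of the down-set of $Z$ with coefficients $\xi\mapsto H^1(Z_\xi;N)$. A class in $H^1(Z_\xi;N)$ vanishes locally, and hence on all sufficiently small closed subsets. So every cochain vanishes at a later stage. This proves (6.1).

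The finitely generated subdiagrams of the $M_n$ form a countable directed system. By (6.1), $M$ is the colimit of a cofinal sequence $W_1\to W_2\to\cdots$ of them. With Lemma 3.1, this proves (1).

If $M$ has torsion-free stalks, each $W=W_i$ is a diagram of free groups. Since the nerve of $P_n$ has dimension at most one, $\operatorname{map}_{P_n}(W,N_n)$ is computed by the two-term complex
$$\prod_\xi\operatorname{Hom}(W(\xi),N_n(\xi))\to\prod_{\eta<\xi}\operatorname{Hom}(W(\xi),N_n(\eta)).$$
So $[W_i,\Sigma^jN]=0$ for $j\ge2$, by (6.1). The Milnor sequence gives (2).

Every subsheaf $I\subset\mathbb Z_X$ is countable and has torsion-free stalks. By (2) and $H^4(X;N)=0$, we get $\operatorname{Ext}^4_X(\mathbb Z_X/I,N)=0$. Baer's criterion gives (3). ∎

By Theorem A, the fields in Theorem C correspond to countable complexes $C$ with cohomology sheaves $\mathcal H^1C=0$ and $\mathcal H^0C=M$. For such a complex, $H^i(Z;C)=H^i(Z;M)$ for $i=0,1$. By Lemma 6.1(1), $C$ is countable if and only if $M$ is.

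Let $B^0\subset Z^0\subset C^0$ be the sheaves of boundaries and cycles. Let $\kappa(C)\in\operatorname{Ext}^3_X(M,M)$ be the Yoneda class of
$$0\to M\to C^0/B^0\to C^1\to Z^0\to M\to0.\tag{6.2}$$
It is invariant under quasi-isomorphism. We show that it takes every value and that it determines $C$.

**Models.** Choose an injective resolution $M\to I^0\to I^1\to I^2\to I^3\to0$, with differential $\partial$. For $f:I^0\to I^3$, let $C(f)$ have even part $I^0\oplus I^2$, odd part $I^1\oplus I^3$, and differential $\partial+f$. Its cohomology is $M$, in even degree.

The coordinate projections map the sequence (6.2) for $C(f)$ to the injective resolution. The last component of this map is $-f|_M:M\to I^3$. So $\kappa(C(f))=[f|_M]$, up to a fixed sign. Since $I^3$ is injective, every class occurs.

**Equal classes give isomorphic models.** Suppose $[f|_M]=[f'|_M]$. By injectivity there are $h:I^0\to I^2$ and $h':I^1\to I^3$ with $f-f'=\partial h+h'\partial$. Then $1+h-h'$ is an isomorphism $C(f)\to C(f')$ that induces the identity on $M$.

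**Every $C$ has a model.** Let $I$ be an injective sheaf, regarded as a 2-periodic complex concentrated in one parity. Chain homotopy classes of maps from a complex to $I$ are the homomorphisms from its cohomology sheaf of that parity to $I$. So morphisms in $D_2$ into $I$, or into a finite iterated cone of such complexes, are represented by chain maps.

We show, by induction on the length $\ell\le3$ of the resolution, that $C\cong C(f)$ for some $f$, by an isomorphism that is the identity on $M$. The inclusion $M\subset I^0$ gives a map $C\to I^0$. For $\ell=0$ it is an isomorphism in $D_2$.

For $\ell>0$, its cone $C'$ has cohomology $I^0/M$, in even degree. By induction, $C'$ is the complex $I^1\to I^2\to I^3$ made 2-periodic, with $I^1$ and $I^3$ even. There is no extra term in its differential, since this resolution has length at most two.

The morphism $I^0\to C'$ is represented by a chain map with components $I^0\to I^1$ and $I^0\to I^3$. The first component is $\partial$, because the morphism induces the quotient map on cohomology. After a change of signs, the fibre of this chain map is some $C(f)$. That fibre is isomorphic to $C$.

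This proves the bijection in Theorem C. The vanishing statement is Lemma 6.1(2).

**An example with $\operatorname{Ext}^3\ne0$.** On $[0,1]$, let $S$ be the skyscraper sheaf $\mathbb Z/2$ at $0$. Let $N$ be the direct sum, over $n\ge1$, of the extensions by zero of the constant sheaf $\mathbb Z/2$ on $(2^{-2n-1},2^{-2n})$. Then
$$H^1([0,1];N)=\bigoplus_n\mathbb Z/2,\qquad H^1((0,1];N)=\prod_n\mathbb Z/2.$$
So the local cohomology group $H^2_{\{0\}}(N)$ is $\prod\mathbb Z/2\big/\bigoplus\mathbb Z/2$, and the higher groups vanish. Therefore
$$\operatorname{Ext}^3_X(S,N)=\operatorname{Ext}^1_{\mathbb Z}\bigl(\mathbb Z/2,H^2_{\{0\}}(N)\bigr)\ne0.$$
The countable sheaf $M=S\oplus N$ thus has $\operatorname{Ext}^3_X(M,M)\ne0$. ∎

## 7. A dimension bound is necessary

**Proposition 7.1.** *For every prime $p$ there are a finite complex $X$ of dimension $2p$ and a $\Lambda$-local Kirchberg field $A$ over $X$ such that no object of $D_2(X,\Lambda)$ satisfies (1.1) compatibly with restriction.*

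*Proof.* Let $X$ be the $2p$-skeleton of the infinite lens space $B\mathbb Z/p$, with one cell in each dimension. Let $A=C(X)\otimes D$, where $D$ is the stable UCT Kirchberg algebra with $K_0(D)=\Lambda$ and $K_1(D)=0$.

Suppose $C$ satisfies (1.1). The unit of $K^0(X)\otimes\Lambda$ defines a morphism $\Lambda_X\to C$ in $D_2(X,\Lambda)$. It is an isomorphism on stalk cohomology, and hence an isomorphism. So
$$K^0(X)\otimes\Lambda\cong H^{\mathrm{even}}(X;\Lambda)=\Lambda\oplus(\mathbb Z/p)^p.$$

On the other hand, the classical computation of the K-theory of lens spaces gives $K^0(X)=\mathbb Z[z]/((1+z)^p-1,\ z^{p+1})$. (See [Ka]; for $p=2$ the space is $\mathbb{RP}^4$.) The reduced group is therefore $\mathbb Z[\zeta_p]/(\zeta_p-1)^p$. It is a $p$-group. It is not killed by $p$, since $p$ has $(\zeta_p-1)$-adic valuation $p-1$. As $p$ is not invertible in $\Lambda$, this is a contradiction. ∎
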